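\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cM{\mathcal{M}}
\def\cW{\mathcal{W}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\hP{\widehat{\mathcal{P}}}
\def\hM{\widehat{\mathcal{M}}}
\def\bA{\mathbf{A}}
\def\bB{\mathbf{B}}
\def\bC{\mathbf{C}}
\def\e{\varepsilon}
\def\hook{\mathbin{\lrcorner}}
\def\Ext{\operatorname{Ext}}
\def\Pic{\operatorname{Pic}}
\def\qed{\hfill$\Box$\par\medskip}
\title{\bf On an Isomonodromic Structure for Hamiltonian Systems
with the Painlev\'e Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We consider polynomial Hamiltonian systems of arbitrary order whose principal
part is integrable by a fibration in principally polarized abelian varieties,
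with a section, reduced fibers and generic Picard number one. We prove that such
a system with the Painlev\'e property either has a factor of half its order or
is the isomonodromy equation of a linear differential equation with rational
coefficients. The linear equation is recovered from the space of initial
conditions, and no spectral curve is assumed.
\end{abstract}

\section{Introduction}\label{sec:intro}

Isomonodromy equations \cite{JMU} have the Painlev\'e property, by theorems of
Miwa \cite{Miwa} and Malgrange \cite{Mal}. It has long been expected that,
conversely, an irreducible system with the Painlev\'e property is
isomonodromic. For the six Painlev\'e equations this is classical and was
checked one equation at a time; Rains \cite{Rains} explains the second order
case by derived equivalences of surfaces. In higher order a Lax pair is usually
part of the definition of the system \cite{KNS}, or is built from a given
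separation curve \cite{BDM}. We know of no result in arbitrary order that
deduces a Lax pair from the Painlev\'e property. This article proves one for the
class of systems described below. Takano and his collaborators \cite{ST,MMT},
and Iwasaki and Okada \cite{IO} in the remaining case $\mathrm{P_I}$, showed that
Okamoto's space \cite{Ok} determines the nonlinear equation. We shall see that
the space produces the linear equation as well.

Let $T$ be a disc and $\K$ the field of meromorphic functions on $T$. Consider
\begin{equation}\label{eqn:H}
\frac{dq_i}{dt}=\frac{\partial H}{\partial p_i},\qquad
\frac{dp_i}{dt}=-\frac{\partial H}{\partial q_i}\qquad(i=1,\dots,g),
\end{equation}
where $H$ is a polynomial in $x=(q,p)\in U:=\C^{2g}$ with coefficients
holomorphic on $T$. As in Chiba \cite{Ch2}, the variables carry positive integer
weights with $\deg q_i+\deg p_i=w$. We assume that $H=H_0+(\text{terms of lower
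weight})$, where the {\sl principal part} $H_0$ is homogeneous of weight $w+1$
and independent of $t$. The {\sl Painlev\'e property} means that every local
solution extends meromorphically to $T$.

\medskip\noindent
{\bf $\bullet$ Conditions on the principal part}. The first condition is a
global form of algebraic complete integrability \cite{AvM}.
\begin{itemize}
\item[(A)] There is a smooth variety $Y\supset U$, with $U$ open and dense, to
which the $\C^*$-action extends and $\omega=\sum dp_i\wedge dq_i$ extends as a
symplectic form. Homogeneous first integrals $F_1,\dots,F_g$ of $H_0$, in
involution, define a flat projective morphism $\pi:Y\to B:=\C^g$ with connected
fibers. No trajectory of $H_0$ is contained in $Y\setminus U$.
\item[(B)] The fibers of $\pi$ are reduced, $\pi$ has a $\C^*$-invariant section
$\Sigma$, and some line bundle $L$ on $Y$ induces a principal polarization on the
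smooth fibers.
\end{itemize}
We write $v_i$ for the Hamiltonian vector field of $F_i$. The smooth fibers are
abelian varieties, and they need not be Jacobians or Prym varieties. For
$\mathrm{P_I}$, $\mathrm{P_{II}}$ and $\mathrm{P_{IV}}$ the variety $Y$ is the
union of the completed level curves of $H_0$. For the first Painlev\'e hierarchy
it is the relative compactified Jacobian of the curves
$y^2=z^{2g+1}+F_1z^{g-1}+\dots+F_g$.

\medskip\noindent
{\bf $\bullet$ Lax pairs}. Let $d/dt$ be the derivation of $\K(x)$ defined by
\eqref{eqn:H}. A {\sl Lax pair} consists of square matrices $\bA,\bB$ over
$\K(x,z)$ such that
\begin{equation}\label{eqn:lax}
\frac{d\bA}{dt}-\frac{\partial\bB}{\partial z}+[\bA,\bB]=0 .
\end{equation}
Then \eqref{eqn:H} deforms the equation $\partial\Psi/\partial z=\bA\Psi$
isomonodromically. We call the pair {\sl faithful} if, for
$\zeta_i\in\K(x)$ and a matrix $\bC$ over $\K(x,z)$,
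\begin{equation}\label{eqn:faithful}
\sum_i\zeta_i\frac{\partial\bA}{\partial x_i}
-\frac{\partial\bC}{\partial z}+[\bA,\bC]=0
\quad\Longrightarrow\quad\zeta_1=\dots=\zeta_{2g}=0 .
\end{equation}
Thus \eqref{eqn:H} is the only isomonodromic direction in the
$(2g+1)$-parameter family $\bA$. This excludes Lax pairs from which some of the
unknowns can be removed by a gauge transformation.

\medskip\noindent
{\bf $\bullet$ The space of initial conditions}. Introduce a parameter $\e$ of
weight one, and put $H_\e(x,t)=\e^{w+1}H(\e^{-1}\cdot x,t)$, where the dot is the
$\C^*$-action. The rescaled system is the vector field
\[
D=\e\,\partial_t+(\text{Hamiltonian vector field of }H_\e).
\]
It has weight one, and becomes $d/dt$ at $\e=1$. By a {\sl space of initial
conditions} we mean a $\C^*$-equivariant formal deformation $X$ of $Y\otimes\K$
over $\K[[\e]]$ which contains the trivial deformation of $U$ as a chart, and on
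which $\omega$ and $D$ are regular. For $\mathrm{P_I}$, where $w=5$, one is
obtained by inserting $\e$ into the orbifold gluing of \cite{IO}:
\[
q=\frac1{s^2},\qquad
p=-\frac2{s^3}-\frac{\e^4ts}2-\frac{\e^5s^2}2+\frac{rs^3}2 .
\]
There $H_\e$ has polar part $\e^5/s$. No elliptic function has a single simple
pole, so $H_0$ extends to $X$ modulo $\e^5$ and no further. The general
situation is similar.

\begin{theorem}\label{thm1}
Suppose that \eqref{eqn:H} has the Painlev\'e property and satisfies {\rm(A)}.
Then it has a space of initial conditions $X$ on which every $F_i$ extends to a
homogeneous function modulo $\e^w$. The obstructions to extending these one
order further are
\[
\kappa_i=v_i\hook c\in H^1(Y,\cO)\otimes\K
\]
for a $\K$-linear combination $c$ of divisor classes. If $c$ vanishes on the
smooth fibers, then every $F_i$ extends to a homogeneous function on $X$.
\end{theorem}

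Our main result is the following converse to the theorem of Miwa and Malgrange.

\begin{theorem}\label{thm2}
Suppose that $H_0$ satisfies {\rm(A)} and {\rm(B)}, and that the generic fiber of
$\pi$ has Picard number one over $\C(B)$. If \eqref{eqn:H} has the Painlev\'e
property, then one of the following holds.
\begin{itemize}
\item[\rm(i)] There are $\widetilde F_1,\dots,\widetilde F_g\in\K[x]$ with
principal parts $F_1,\dots,F_g$ which satisfy a closed system of order $g$, that
is, $d\widetilde F_i/dt\in\K[\widetilde F_1,\dots,\widetilde F_g]$.
\item[\rm(ii)] System \eqref{eqn:H} has a faithful Lax pair.
\end{itemize}
\end{theorem}

This is deduced from a property of $X$ alone, which needs no assumption on the
Picard number.

\begin{theorem}\label{thm3}
Assume {\rm(A)} and {\rm(B)}. Suppose that \eqref{eqn:H} has a space of initial
conditions on which the $F_i$ extend modulo $\e^w$, with obstructions
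$\kappa_1,\dots,\kappa_g$ that are linearly independent on the generic fiber.
Then \eqref{eqn:H} has a faithful Lax pair.
\end{theorem}

Under the hypotheses of Theorem \ref{thm2}, the class $c$ restricts to
$\hbar\,c_1(L)$ on the smooth fibers, for some $\hbar\in\K$. If $\hbar\ne0$, the
$\kappa_i$ are independent and Theorem \ref{thm3} gives (ii). If $\hbar=0$, the
$F_i$ extend to homogeneous functions $\widetilde F_i$ on $X$. Since
$H^0(Y,\cO)=\C[F]$, induction on the weight shows that every homogeneous function
on $X$ lies in $\K[\widetilde F,\e]$. Applying this to $D\widetilde F_i$ and
putting $\e=1$ gives (i). So Theorem \ref{thm2} follows from the other two.

Theorem \ref{thm1} is proved in \S\ref{sec:space}, and Theorem \ref{thm3} in
\S\S\ref{sec:poincare}--\ref{sec:linear}. We deform a Poincar\'e sheaf on
$Y\times_BY$ while the first factor deforms to $X$. This forces the chart $U$ of
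the second factor to become a Weyl algebra, and the sheaf becomes the linear
equation. That Fourier--Mukai duality turns commutative deformations into
noncommutative ones is an idea of Polishchuk and Rothstein \cite{PR}, Toda
\cite{Toda}, and Arinkin, Block and Pantev \cite{ABP}. The last paper is closest
to our \S\ref{sec:weyl}. Poincar\'e sheaves over all singular fibers have been
constructed for compactified Jacobians \cite{Ar} and related fibrations; see
\cite{MSY}. We need one only outside codimension three, and there it can be
constructed without a curve.

\section{Construction of the Space of Initial Conditions}\label{sec:space}

We begin with a lemma whose first part is essentially due to Matsushita
\cite{Mat}.

\begin{lemma}\label{lem:coh}
Assume {\rm(A)}. Let $L'$ be a line bundle on $Y$ with $c_1(L')^g\neq0$ on the
smooth fibers. Then $H^*(Y,\cO)$ is the exterior algebra over $\C[F]$ on the
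classes $\psi_i=v_i\hook c_1(L')$. Moreover each $v_i$ has nonnegative weight.
\end{lemma}
{\it Proof}. As $K_Y$ is trivial, $H^j(Y,\cO)$ is a torsion-free $\C[F]$-module
by Koll\'ar's theorem \cite{Ko}. Its rank is $\binom gj$. The trace
$H^g(Y,\cO)\cong H^g(Y,K_{Y/B})\to\C[F]$ sends $\psi_1\cdots\psi_g$ to a nonzero
constant, a multiple of the degree of $L'$ on the fibers. Cup product followed by
trace therefore splits the map from the exterior algebra to $H^*(Y,\cO)$. The
complement is torsion-free of rank zero, so it vanishes.

A polynomial vector field of negative weight generates an algebraic action of
$\C$ on $U$. For $v_i$ this would give rational curves in an abelian variety. \qed

The proof of Theorem \ref{thm1} takes four steps. Using the flow to produce
charts at the poles is a classical device; compare \cite{AvM,Ch1}.

{\bf 1.} The flow $\varphi_\tau$ of $H_0$ on $Y$ is complete, since it preserves
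the compact fibers. By (A) the open sets $U_\tau=\varphi_{-\tau}(U)$,
$\tau\in\C$, cover $Y$. We use $\varphi_\tau$ as coordinates on $U_\tau$.

Let $y\in U_\tau\cap U_{\tau'}$. Join $\tau$ to $\tau'$ by a path avoiding the
discrete set $\{\sigma:\varphi_\sigma(y)\notin U\}$. Along it, solve Hamilton's
equations with time $\sigma$ and Hamiltonian $H_\e(x,t+\e\sigma)$. For $x$ near
$\varphi_\tau(y)$ and small $\e$ this gives a symplectic map
$G_{\tau'\tau}(x;t,\e)$, holomorphic in all variables and equal to
$\varphi_{\tau'-\tau}$ at $\e=0$.

{\bf 2.} For $\e\ne0$ this map is, up to scaling, the continuation of a solution
of \eqref{eqn:H} from $t+\e\tau$ to $t+\e\tau'$. By the Painlev\'e property it
does not depend on the path. Hence the $G_{\tau'\tau}$ satisfy the cocycle
condition. Their expansions in $\e$ define a formal deformation of the complex
manifold $Y$, depending holomorphically on $t$.

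The form $\omega$ is globally defined on it. So is $D$, given on $U_\tau$ by
$\e\partial_t$ and the Hamiltonian $H_\e(x,t+\e\tau)$. An element $\rho\in\C^*$
acts by sending $(x,\e)$ in the chart $\tau$ to $(\rho\cdot x,\rho\e)$ in the
chart $\tau/\rho$.

{\bf 3.} The morphism $\pi$ is projective and the weights of $B$ are positive. So
for an equivariant coherent sheaf on $Y$, each weight space of its cohomology is
finite-dimensional, and is the same in the algebraic and analytic categories.
Applied order by order to the tangent sheaf, this shows that our deformation
comes from an algebraic one over $\cO(T)[[\e]]$. For the same reason the
homogeneous tensors $\omega$ and $D$ are algebraic. So is the trivialization over
$U$, because homogeneous entire functions are polynomials. Extending scalars to
$\K$ gives $X$.

{\bf 4.} The class of $\omega$ in $H^2(Y,\C)\otimes\cO(T)[[\e]]$ has weight $w$,
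so it equals $\e^wc$ with $c$ independent of $\e$. Since $U$ is contractible,
$H^2(Y,\C)$ is spanned by the components of $Y\setminus U$.

We compute the obstructions by Voisin's method \cite{Vo}. Fix $t$ and a smooth
fiber $A=\pi^{-1}(b)$. Suppose that the $F_i$ extend modulo $\e^j$ and that
$[\omega]|_A\equiv0$ modulo $\e^j$. The level set $b$ of the extensions is a
deformation of $A$ modulo $\e^j$. On it $\omega$ is holomorphic and cohomologous
to zero, hence zero.

Locally this level set extends to a Lagrangian submanifold modulo $\e^{j+1}$.
Under $N_{A/Y}\cong\Omega^1_A$, the differences of the local extensions form a
cocycle of closed $1$-forms. Patching by a partition of unity shows that its
class in $H^2(A,\C)$ is, up to sign, the coefficient of $\e^j$ in $[\omega]|_A$.
Its image in $H^1(A,N_{A/Y})=H^1(A,\cO)^g$ consists of the obstructions to
extending the $F_i$, restricted to $A$.

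By Lemma \ref{lem:coh}, a class in $H^1(Y,\cO)$ is determined by its restrictions
to the smooth fibers. So the obstructions vanish for $j<w$, and equal
$\pm v_i\hook c$ for $j=w$; we absorb the sign into $c$. If $c|_A=0$, they vanish
for all $j$. The extensions can be chosen homogeneous, and Theorem \ref{thm1} is
proved.

\section{Construction of a Poincar\'e Sheaf}\label{sec:poincare}

From now on we assume (A) and (B). Put $Z=Y\times_BY$ and $Y_b=\pi^{-1}(b)$, and
let $G\subset Y$ be the locus where $\pi$ is smooth. Since the fibers are reduced,
$Y\setminus G$ has codimension at least two. The variety $Z$ is an integral local
complete intersection. It is smooth along $(G\times_BY)\cup(Y\times_BG)$, and
hence normal. For a sheaf $\cP$ on $Z$ we write $\cP_m$ for its restriction to
$Y\times\{m\}$.

\begin{lemma}\label{lem:P}
There are an invariant open set $Y^\circ\supset G$, with complement of
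codimension at least three in $Y$, and an equivariant sheaf $\cP$ on
$Y\times_BY^\circ$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\cP$ is Cohen--Macaulay of rank one, flat over $Y^\circ$,
invertible on $G\times_BY^\circ$, and trivial on $\Sigma\times_BY^\circ$.
\item[\rm(b)] For a smooth fiber $A$, its restriction to $A\times A$ is the
Poincar\'e bundle, up to line bundles coming from the factors.
\item[\rm(c)] For every $m\in Y^\circ$ the Kodaira--Spencer map induces an
isomorphism of algebras $\bigwedge^*\cT_mY\to\Ext^*_Y(\cP_m,\cP_m)$.
\end{itemize}
\end{lemma}

The proof takes six steps. Step 3 adapts an argument of Mumford and Arinkin
\cite{Ar}, and step 4 is the method of \cite{BKR,BM}.

{\bf 1.} Fix a relatively ample bundle. Take Simpson's moduli space \cite{Si} of
semistable sheaves on the fibers of $\pi$ with the Hilbert polynomial of
$L|_{Y_b}$. It is projective over $B$. The Euler characteristic of these sheaves
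is one, so all of them are stable and there is a universal sheaf $\cP$.

Let $M$ be the closure, with reduced structure, of the set of translates of $L$ on
the smooth fibers. As $L$ is principal, $\Sigma$ identifies $M$ with $Y$ over the
regular values of $\pi$. By Sard's theorem and the irreducibility of $M$, there is
an open set $B'\subset B$, with complement of codimension at least two, over which
$d\pi$ has rank at least $g-1$ and the fibers $M_b$ have dimension $g$. In steps
2--5 we work over $B'$.

{\bf 2.} The flows of the $v_i$ give a holomorphic action of $\C^g$ on $Y$, whose
orbits have dimension at least $g-1$. It acts on $M$ by pull-back. For $s\in\C^g$
put $\alpha_s=s^*L\otimes L^{-1}$. The operation
$\mathcal E\mapsto s^*\mathcal E\otimes\alpha_s^{-1}$ preserves Hilbert
polynomials and stability. By the theorem of the square it fixes a dense subset of
$M$, hence all of $M$. So there are line bundles $N_s$ on $M$, multiplicative in
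$s$, with
\begin{equation}\label{eqn:square}
(s\times1)^*\cP\cong\cP\otimes(\alpha_s\boxtimes N_s).
\end{equation}

The locus where $\cP_m$ is not Cohen--Macaulay is therefore $\C^g$-invariant. It
has dimension at most $g-2$, because $\cP_m$ is pure, so it is empty. In
particular $\cP$ is invertible on $G\times_BM$.

{\bf 3.} We claim that for $m\in M_b$ the set
\[
\Gamma_m=\{m'\in M_b:\Ext^*_Y(\cP_m,\cP_{m'})\ne0\}
\]
has dimension at most one. Let $\widetilde Y$ and $\widetilde M$ be equivariant
resolutions of a component of $Y_b$ and of an arbitrary component of $M_b$. Extend
$\cP$ from the part lying over $G$ to a line bundle on
$\widetilde Y\times\widetilde M$. It defines a morphism
$a:\widetilde M\to\Pic(\widetilde Y)$.

By \eqref{eqn:square}, the class $a(s\cdot m')-a(m')-\alpha_s$ lies in the
countable group generated by the boundary divisors. By continuity in $s$ it is
zero. Hence the image of $da$ at every point contains the pull-backs of the classes
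$v_i\hook c_1(L)$. By Lemma \ref{lem:coh} their span does not change if $L$ is
replaced by a relatively ample bundle.

Take a closed orbit in $\widetilde Y$ of the Zariski closure of $\C^g$ in
$\operatorname{Aut}^0(Y_b)$. This orbit and its image in $Y_b$ are abelian
varieties. On the image the $v_i$ span at least $g-1$ dimensions, and contraction
with an ample class is injective. Pull-back of $H^1(\cO)$ to the orbit is also
injective. Thus $da$ has rank at least $g-1$, and the fibers of $a$ have dimension
at most one.

Now $\Gamma_m$ is the support of the perfect complex on $M$ with fibers
$R\mathrm{Hom}(\cP_m,\cP_{m'})$. By \eqref{eqn:square} this complex is unchanged by
tensoring with $N_s$. Let $C\to\widetilde M$ be a smooth projective curve lying
over $\Gamma_m$. The pull-back of the complex to $C$ has a cohomology sheaf of some
rank $r>0$. Its determinant shows that $N_s^{r}|_C$ is trivial for all $s$, and so
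$N_s|_C$ is trivial for all $s$.

By \eqref{eqn:square} the restriction of $\cP$ to $\{y\}\times C$ is then
independent of $y$ in an open orbit. The seesaw principle shows that $a$ is
constant on $C$. This proves the claim.

{\bf 4.} Let $Q$ be the perfect complex on $M\times M$ whose fiber at $(m,m')$ is
dual to $R\mathrm{Hom}(\cP_m,\cP_{m'})$. Off the diagonal, $\Ext^0$ and
$\Ext^{2g}$ vanish by stability and Serre duality. So $Q$ has homological dimension
at most $2g-2$ there.

Distinct translates of $L$ on a smooth fiber have no $\Ext$ groups between them.
By step 3, the support of $Q$ off the diagonal thus has dimension at most
$(g-1)+g+1$, hence codimension at least $2g$. The intersection theorem
\cite[Cor.~5.5]{BM} says that the codimension of the support of a nonzero perfect
complex is at most its homological dimension. So $Q$ is supported on the diagonal.

The restriction $Q_m$ to $\{m\}\times M$ is obtained from $\cO_m$ by applying the
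transform with kernel $\cP$ and then its left adjoint. It is supported at $m$ and
has amplitude in $[-2g,0]$. The sheaf $\cP_m$ is simple, and its Kodaira--Spencer
map is injective. Therefore the adjunction map $Q_m\to\cO_m$ is an isomorphism on
$H^0$; see \cite[\S6]{BKR}.

By the second part of the intersection theorem \cite[Cor.~5.6]{BM}, \cite{BI}, a
complex with these properties on a variety of dimension $2g$ is isomorphic to
$\cO_m$, and the variety is smooth at $m$. Hence $M$ is smooth and (c) holds on
$M$. Taking the top degree in (c) and using Serre duality, we see that $K_M$ is
trivial.

{\bf 5.} Both canonical bundles being trivial, the birational map
$Y\dashrightarrow M$ is an isomorphism in codimension one. Its indeterminacy locus
$I$ is $\C^g$-invariant and lies over the critical values. After removing from $B'$
a further set of codimension two, each $I\cap Y_b$ has dimension at most $g-1$. It
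is then a finite union of closed orbits as in step 3, and contains no rational
curve.

Consider the strict transform on $Y$ of a relatively very ample divisor on $M$. Its
base locus lies in $I$. If it were not $\pi$-nef, the cone theorem \cite{KM} would
give a rational curve in $I$. So it is $\pi$-nef, and relatively semiample by the
base point free theorem \cite{KM}. Thus $Y\to M$ is a morphism. It is birational
and preserves the volume forms up to a unit, so it is an isomorphism.

{\bf 6.} We now have $\cP$ on the part of $Z$ over $B'$, where it is
Cohen--Macaulay of rank one. Extend it to a reflexive sheaf on $Z$, which is
invertible on the smooth locus. Twist it by a line bundle from the second factor so
that it is trivial on $\Sigma\times_BY$. A reflexive sheaf of rank one on a normal
variety admits a $\C^*$-linearization. We may therefore replace $B'$ by the union
of its translates.

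Put $Y^\circ=G\cup\pi^{-1}(B')$. Since the fibers are reduced, its complement has
codimension at least three. Properties (a) and (b) are clear, and it remains to
check (c) for $m\in G$. With $b=\pi(m)$, a local section through $m$ extends
$\cP_m$ to a line bundle near $Y_b$. Hence
\[
\Ext^*_Y(\cP_m,\cP_m)=\Ext^*_Y(\pi^*\cO_b,\pi^*\cO_b)
=\textstyle\bigwedge^*\cT_bB\otimes H^*(Y_b,\cO).
\]
By Lemma \ref{lem:coh} this is an exterior algebra on $2g$ generators. So on $G$
the Kodaira--Spencer map is a map of vector bundles of equal rank. It is an
isomorphism outside codimension two, hence everywhere. This proves Lemma
\ref{lem:P}.

\section{The Weyl Algebra}\label{sec:weyl}

Let $X$ be as in Theorem \ref{thm3}, and extend scalars to $\K$ throughout. Let
$\cD$ be the sheaf of differential operators on the second factor $Y^\circ$. Then
$\cM=\cP\otimes_{\cO_{Y^\circ}}\cD$ is a right module over $\cO_Y\boxtimes\cD$, and
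$\cM\otimes^L_\cD\cO_{Y^\circ}=\cP$. The advantage of $\cM$ over $\cP$ is that it
is rigid.

\begin{lemma}\label{lem:rigid}
Let $V\subset Y^\circ$ be an affine open set. On $Y\times V$ we have
$\operatorname{End}(\cM)=\cO(V)$ and $\Ext^i(\cM,\cM)=0$ for $i>0$.
\end{lemma}
{\it Proof}. By adjunction these groups are
$\Ext^i_{Y\times V}(\cP,\cP\otimes\cD)$. Filter $\cD$ by order. By Lemma
\ref{lem:P}(c), the first page of the resulting spectral sequence consists of the
sections of $\bigwedge^i\cT_V\otimes\operatorname{Sym}^k\cT_V$. The extension
between consecutive graded pieces is the Atiyah class of $\cP$ along $V$, which is
the Kodaira--Spencer class. So the first differential is the Koszul map
\[
\textstyle\bigwedge^i\cT_V\otimes\operatorname{Sym}^k\cT_V\longrightarrow
\bigwedge^{i+1}\cT_V\otimes\operatorname{Sym}^{k-1}\cT_V .
\]
This complex is exact except at $i=k=0$. \qed

It follows that $\cM|_{Y\times V}$ has a flat deformation $\hM$ over
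$\cO_X\boxtimes\cD$, unique up to isomorphism. Its endomorphism ring $\cW(V)$ is a
flat deformation of $\cO(V)$ as an associative $\K[[\e]]$-algebra. The sheaf
$\hP=\hM\otimes_\cD\cO$ is a flat deformation of $\cP$, with commuting actions of
$\cO_X$ and $\cW(V)$. All these objects are understood as inverse systems modulo
powers of $\e$.

To glue them, deform the smooth affine variety $\Sigma$ to an invariant
$\widehat\Sigma\subset X$. Choose a section of $\hP|_{\widehat\Sigma\times V}$
lifting the trivialization in Lemma \ref{lem:P}(a). The automorphism group
$1+\e\cW(V)$ of the deformation acts simply transitively on these choices. A
deformation with such a section is therefore unique up to a unique isomorphism.
Using invariant sets $V$ and homogeneous choices, we obtain equivariant sheaves
$\hM$ and $\hP$ on $Y\times Y^\circ$, and a sheaf of algebras $\cW$ on $Y^\circ$.

\begin{lemma}\label{lem:bracket}
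The sheaf $\cW$ is commutative modulo $\e^w$. The bracket
$\e^{-w}[\,\cdot\,,\cdot\,]$ reduces to a Poisson bivector $\beta$ which is
nondegenerate everywhere, and $\beta(dF_i,dF_k)=0$ for all $i,k$.
\end{lemma}
{\it Proof}. Suppose that $\cW$ is commutative modulo $\e^j$, where $1\le j\le w$.
Then $\e^{-j}[\,\cdot\,,\cdot\,]$ reduces to a bivector $\beta_j$ of weight $-j$.

Multiplication by the extension of $F_i$ is an endomorphism of $\hM/\e^j$. Lift it
to $\widehat F_i\in\cW(V)$, which reduces to $F_i$. Also lift the extension of $F_i$
to functions $F_{i,\alpha}$ on the members of an affine cover of $X$. The operators
\begin{equation}\label{eqn:e}
e_{i,\alpha}=\e^{-j}(\widehat F_i-F_{i,\alpha})
\end{equation}
are defined on $\hP$. Modulo $\e$ they commute with functions on the first factor,
and satisfy $[e_{i,\alpha},f]=\beta_j(dF_i,df)$ for functions $f$ on the second.
Their differences form, up to sign, the obstruction cocycle of $F_i$ at order $j$.
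So the Kodaira--Spencer map sends the vector field $\beta_j(dF_i)$ to that
obstruction times the identity of $\cP$.

If $j<w$, this gives $\beta_j(dF_i)=0$ for all $i$. Then
$\beta_j=\sum b_{kl}\,v_k\wedge v_l$ with $b_{kl}$ regular on $G$, hence on $Y$. By
Lemma \ref{lem:coh} such a bivector cannot have negative weight unless it is zero.
This proves commutativity modulo $\e^w$.

Let $j=w$ and $\beta=\beta_w$. Over a smooth fiber $A$, the Kodaira--Spencer map
identifies the vertical tangent space with $H^1(A,\cO)$. So the fields
$\beta(dF_i)$ are vertical, and they are generically independent because the
$\kappa_i$ are. Hence $\beta$ is generically nondegenerate. The function
$\langle\beta^g,\omega^g\rangle$ has weight zero, so it is a nonzero element of
$\K$. \qed

Put $U^\circ=U\cap Y^\circ$, and let $W$ be the algebra spanned by the homogeneous
sections of $\cW$ over $U^\circ$. Since $U\setminus U^\circ$ has codimension at
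least three,
\begin{equation}\label{eqn:hartogs}
H^0(U^\circ,\cO)=\K[U],\qquad H^1(U^\circ,\cO)=0 .
\end{equation}
Thus $W/\e W=\K[U]$, and $W$ has no elements of negative weight.

\begin{lemma}\label{lem:weyl}
The algebra $W$ is the Weyl algebra over $\K[\e]$ on homogeneous generators
$\lambda_i,\mu_i$ $(1\le i\le g)$, with
\[
[\lambda_i,\lambda_k]=[\mu_i,\mu_k]=0,\qquad[\mu_i,\lambda_k]=\e^w\delta_{ik}.
\]
They can be chosen so that $\lambda=(\lambda_1,\dots,\lambda_g)$, taken modulo
$\e$, is generically finite on the generic fiber of $\pi$.
\end{lemma}
{\it Proof}. The equivariant formal Darboux theorem at the origin gives homogeneous
canonical coordinates for $\beta$. They are polynomial coordinates because the
weights are positive. The fibers are Lagrangian for $\beta$, and every Lagrangian
subspace is transversal to a coordinate Lagrangian subspace. So the last assertion
holds after some substitutions $(\lambda_i,\mu_i)\mapsto(\mu_i,-\lambda_i)$.

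Lift the coordinates to homogeneous elements of $W$, and suppose that their
brackets are correct modulo $\e^{w+j}$. By the Jacobi identity the leading errors
are the coefficients of a closed polynomial $2$-form. Adding $\e^j$ times the
coefficients of a suitable primitive to the generators removes these errors. The
process stops, since negative weights do not occur. The ordered monomials form a
basis of $W$ because they do so modulo $\e$. \qed

\begin{lemma}\label{lem:flow}
On $\hP[\e^{-1}]$ over $Y\times U^\circ$ there is a homogeneous operator $\nabla$
which commutes with $\e$ and all $\lambda_i,\mu_i$, and satisfies $[\nabla,f]=Df$
for $f\in\cO_X$.
\end{lemma}
{\it Proof}. Extend $D$ to $\cO_X\boxtimes\cD$ so that it kills the differential
operators defined over $\C$. Over an affine $V$, the obstruction to lifting this
derivation to $\hM$ lies in $\Ext^1(\hM,\hM)$, which vanishes by Lemma
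\ref{lem:rigid}. The lifts form a torsor under $\cW$. By \eqref{eqn:hartogs} there
is a homogeneous lift $\nabla_0$ over $U^\circ$, and it acts on $\hP$.

The commutator with $\nabla_0$ is a derivation of $W$ which equals $\e\partial_t$
on $\K$. Subtract the derivation that applies $\e\partial_t$ to the coefficients of
the ordered monomials. The difference is $\K[\e]$-linear. Derivations of a Weyl
algebra are inner once $\e$ is inverted, so the difference is
$\e^{-w}[\widehat H,\,\cdot\,]$ for a homogeneous $\widehat H\in W$. Put
$\nabla=\nabla_0-\e^{-w}\widehat H$. \qed

\section{Linear Differential Equations}\label{sec:linear}

So far everything is formal in $\e$. The grading now allows us to put $\e=1$. Let
$P$ be the span of the homogeneous sections of $\hP$ over $U\times U^\circ$. It is
a graded module over $\K[x]\otimes W$ without $\e$-torsion. Put
$Z_U=Z\cap(U\times U)$, an integral affine variety of dimension $3g$.

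\begin{lemma}\label{lem:finite}
The module $P$ is finitely generated, and $P/\e P$ is a torsion-free
$\K[Z_U]$-module of rank one.
\end{lemma}
{\it Proof}. All cohomology is taken on $U\times U^\circ$. There $\cP$ is
Cohen--Macaulay, and the omitted part of $Z_U$ has codimension at least three. By
Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}, the $\K[Z_U]$-modules
$H^0(\cP)$ and $H^1(\cP)$ are finitely generated. The second is a torsion module.

Let $J_j\subset H^0(\cP)$ be the submodule of sections that lift modulo $\e^j$. Let
$I_j$ be the kernel of $\e^j:H^1(\cP)\to H^1(\hP/\e^{j+1})$. The connecting
homomorphisms give $J_j/J_{j+1}\cong I_j/I_{j-1}$. The increasing chain $I_j$
stabilizes. So the $J_j$ stabilize at a submodule $J$ of rank one.

Weight spaces are finite-dimensional, so the Mittag-Leffler condition gives
$P/\e P=J$. As the weights are bounded below, lifts of generators of $J$ generate
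$P$. \qed

Consider the vector space
\[
E=\bigl(P/(\e-1)P\bigr)\otimes_{\K[x,\lambda]}\K(x,\lambda).
\]
Because of the grading, its dimension is the rank of $P$ over $\K[x,\lambda,\e]$.
This polynomial ring has $3g+1$ variables, and by Lemma \ref{lem:finite} the
Hilbert function of $P$ has the same order of growth. Hence $\dim E$ is finite. By
Lemma \ref{lem:weyl} the map $(x,\lambda):Z_U\to\mathbb A^{3g}$ is dominant. So an
element of $P$ that is nonzero modulo $\e$ is not torsion, and $E\ne0$.

The operators $\mu_i$ and $\nabla$ are commuting connections on $E$ along
$\partial/\partial\lambda_i$ and $d/dt$. Write a basis of $E$ as a column
$\mathbf e$, and put $\mu_i\mathbf e=\bA_i\mathbf e$ and
$\nabla\mathbf e=\bB_0\mathbf e$. Then the system
\begin{equation}\label{eqn:pfaff}
\frac{\partial\Psi}{\partial\lambda_i}=\bA_i\Psi\quad(1\le i\le g),\qquad
\frac{d\Psi}{dt}=\bB_0\Psi
\end{equation}
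has coefficients in $\K(x,\lambda)$ and is integrable.

\begin{lemma}\label{lem:faithful}
No nonzero vector field $\zeta=\sum\zeta_i\,\partial/\partial x_i$ with
$\zeta_i\in\K(x)$ lifts to a connection on $E$ that commutes with all
$\lambda_i$ and $\mu_i$.
\end{lemma}
{\it Proof}. Suppose that $\nabla_\zeta$ is such a lift. Clear denominators and
homogenize. Then $\zeta$ is polynomial in $(x,\e)$ with reduction $\zeta_0\ne0$.
The operator $\nabla_\zeta$ acts on $P'[\e^{-1}]$, where $P'$ is the localization
of $P$ at the prime ideal $(\e)$ of $\K[x,\lambda,\e]$. It commutes with $W$, and
$P$ is finitely generated. So $\Xi=\e^n\nabla_\zeta$ preserves $P'$ for some
$n\ge0$.

Let $\hP_\eta$ be the completed stalk of $\hP$ at the generic point of $Z$. The map
$P'\to\hP_\eta$ is an isomorphism modulo $\e$ by Lemmas \ref{lem:weyl} and
\ref{lem:finite}, hence modulo every power of $\e$. Thus $\Xi$ acts on $\hP_\eta$.
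It commutes with $\cW$, and $[\Xi,f]=\e^n\zeta(f)$ for $f\in\cO_X$.

Pass to the generic point of the first factor. The fiber of $Z$ over it is an
abelian variety $A$ over $\K(x)$. We claim that $\Xi$ has no poles on $A$. Let
$V\subset Y^\circ$ be affine, and let $\hP_V\subset\hP_\eta$ be the module of
sections over the corresponding open set $A_V\subset A$. The map
\[
\hP_V\longrightarrow\hP_\eta/\hP_V
\]
induced by $\Xi$ is linear over $\cO_X$ and $\cW(V)$. Its target is $\e$-adically
separated and has no $\e$-torsion.

If this map is nonzero, divide it by the largest possible power of $\e$. The
reduction is then multiplication by a rational function $\phi$ with a pole on
$A_V$. It commutes with the operators \eqref{eqn:e} for $j=w$. Therefore the
derivatives of $\phi$ along the fields $\beta(dF_i)$ are regular on $A_V$. By Lemma
\ref{lem:bracket} these fields span the tangent bundle of $A$. So $\phi$ has no
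pole, a contradiction. The claim follows.

If $n>0$, the reduction of $\Xi$ is an endomorphism of a line bundle on the complete
variety $A$. It is thus an element $f\in\K(x)$, and replacing $\Xi$ by $(\Xi-f)/\e$
lowers $n$. We may therefore assume $n=0$. Then the reduction of $\Xi$ lifts
$\zeta_0$ to $\cP$ and commutes with functions on the second factor.

Since $F_i$ acts on $\cP$ in the same way from both factors, $\zeta_0(F_i)=0$. So
$\zeta_0$ is a nonzero vertical direction along which the Poincar\'e bundle is
infinitesimally constant. This is impossible by Lemma \ref{lem:P}(b). \qed

It remains to pass from $g$ spectral variables to one.

\begin{lemma}\label{lem:line}
Let $k$ be a field of characteristic zero and $N$ a finite-dimensional integrable
connection over $k(\lambda)$. Substitute $\lambda=a+zb$, where $a$ and $b$ are
$g$-tuples of indeterminates. Then every section over $k(a,b,z)$ that is horizontal
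in $z$ is a $k(a,b)$-linear combination of horizontal sections of $N$.
\end{lemma}
{\it Proof}. Such sections are regular at $z=0$ and are determined by their values
there. By integrability their space is stable under covariant differentiation in
$b$, which at $z=0$ is ordinary differentiation. So it has a basis of sections whose
values at $z=0$ are independent of $b$.

Each of these is the restriction to the line of the formal horizontal section of $N$
at $\lambda=a$ with the same initial value. It thus depends only on $a$ and $zb$.
Hence it is rational in $(a,\lambda)$ and horizontal in $\lambda$. Finally, rational
solutions commute with extension of the field of constants. \qed

Let $\K_0\subset\K$ be a countable subfield over which \eqref{eqn:pfaff} is defined,
and put $k=\K_0(x)$. Apply Lemma \ref{lem:line} to the integrable linear system
\[
\frac{\partial\bC}{\partial\lambda_i}=[\bA_i,\bC]
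+\sum_l\zeta_l\frac{\partial\bA_i}{\partial x_l},\qquad
\frac{\partial\zeta_l}{\partial\lambda_i}=0
\]
for the unknown $(\bC,\zeta)$. By Lemma \ref{lem:faithful}, all its rational
solutions have $\zeta=0$. Choose $a,b\in\C^g$ with coordinates algebraically
independent over $\K_0$, and put
\[
\bA(z)=\sum_ib_i\,\bA_i(a+zb),\qquad\bB(z)=\bB_0(a+zb).
\]
Equation \eqref{eqn:lax} follows from the integrability of \eqref{eqn:pfaff}. Lemma
\ref{lem:line} gives \eqref{eqn:faithful} over $k(a,b)$, and hence over its
extension $\K(x)$. This completes the proof of Theorem \ref{thm3}, and with it that
of Theorem \ref{thm2}.

In the situation of Theorem \ref{thm2}, the proof of Lemma \ref{lem:bracket} shows
that $\beta=\pm\hbar\,\omega^{-1}$, since the difference is vertical and of negative
weight. By \eqref{eqn:square}, the element $\widehat H$ of Lemma \ref{lem:flow} then
reduces to a multiple of $H_0$. So the time part of the Lax pair is built from a
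quantization of the principal part of the Hamiltonian. This agrees with the
observation of Suleimanov \cite{Su}, developed by Zabrodin and Zotov \cite{ZZ}, that
the linear problems of the six Painlev\'e equations contain their own Schr\"odinger
equations.

The converse for arbitrary systems remains open. Our hypotheses exclude nonpositive
weights, which occur for $\mathrm{P_{III}}$, $\mathrm{P_V}$ and $\mathrm{P_{VI}}$,
as well as nonprincipal polarizations and nonreduced fibers. The examples named in
\S\ref{sec:intro} already had Lax pairs. Theorem \ref{thm2} shows that every
irreducible system satisfying its hypotheses must have one.

\end{document}
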